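\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dS}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\musc}{\mu_{\mathrm{sc}}}
\newcommand{\msc}{m_{\mathrm{sc}}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\pr}{\mathbb{P}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The Tracy--Widom range of the SK model]{The optimal range of Tracy--Widom fluctuations for the Sherrington--Kirkpatrick model near the critical temperature}
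\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the log-partition function of the Sherrington--Kirkpatrick model with Ising spins and no external field, at inverse temperature $1+\tau_N$ with $0\le\tau_N=o(N^{-1/6})$. We prove that its variance is asymptotic to
$\frac16\ln N+\frac14N^{2/3}\tau_N^2\var(T)$,
where $T$ has the GOE Tracy--Widom law, and that it fluctuates like a sum of independent Gaussian and Tracy--Widom terms. The limit law was previously known for $\tau_N=o(N^{-1/4})$. Our range is optimal: for $\tau_N\asymp N^{-1/6}$ the variance has order $N^{1/3}$, and no limit law is Tracy--Widom or Gaussian.
\end{abstract}

\maketitle

\section{Introduction}

The Sherrington--Kirkpatrick (SK) model without external field is defined on $\Sigma_N=\{-1,+1\}^N$. At inverse temperature $\beta$, its Hamiltonian and free energy are
\[
H_{N,\beta}(\sigma)=\frac{\beta}{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j,
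\qquad
F_N(\beta)=\ln\sum_{\sigma\in\Sigma_N}e^{H_{N,\beta}(\sigma)},
\]
with independent standard Gaussian couplings $g_{ij}$.

The limit of $F_N/N$ is given by the Parisi formula~\cite{Tal06}. For fixed $\beta<1$, the fluctuations are Gaussian and of order one~\cite{ALR87,CN95}. For fixed $\beta>1$, variance bounds were obtained in~\cite{Cha09,AL26}, and a recent preprint~\cite{OAI26} gives variance of order $N^{1/3}$ and the existence of a limit law.

Near the critical point $\beta=1$, Dey and Kang~\cite{DK26} proved variance asymptotics and a central limit theorem (CLT) whenever $\beta_N\to1$ and $N^{1/3}(1-\beta_N^2)\to c\in(0,\infty]$. At $\beta=1$, bounds were given in~\cite{CL19,Sch26}, and Du and Huang~\cite{DH26} proved a CLT with variance $\frac16\ln N+O(1)$. They showed that the ratio of the Ising and spherical partition functions tends to one.

The spherical model has Tracy--Widom fluctuations for fixed $\beta>1$~\cite{BL16}. Its transition from the Gaussian law takes place at $\beta-1\asymp N^{-1/3}\sqrt{\ln N}$~\cite{Lan22,JKOP}. In the work closest to ours, Cheng, Liu, Shao and Xu~\cite{CLSX26} extended the comparison of Du and Huang and transferred these limit laws to Ising spins for $\beta_N-1=o(N^{-1/4})$. Their bound for the ratio of the partition functions contains the term $N(\beta_N-1)^4$, which is the reason for this restriction.

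We go past that scale by comparing the Ising model with a different spherical model, which has an additional four-spin interaction. This shows that the Tracy--Widom law persists, with a new centering, up to $\beta_N-1=o(N^{-1/6})$, and that it ends there.

\subsection{Main Results}
Let $W$ be the GOE matrix with $W_{ij}=g_{ij}/\sqrt N$ for $i<j$ and independent centered Gaussian diagonal entries of variance $2/N$. Let $\mu$ be the uniform probability measure on $\dS=\{x\in\dR^N:|x|^2=N\}$. The spherical free energy and its limit per spin are
\[
S_N(\beta)=\ln\int e^{\beta H}d\mu,\quad H(x)=\tfrac12x\cdot Wx,
\qquad
\phi(\beta)=\begin{cases}\beta^2/4,&\beta\le1,\\ \beta-\frac34-\frac12\ln\beta,&\beta\ge1.\end{cases}
\]
For $\beta=\beta_N$ we write
\[
\tau=\beta-1,\qquad b=N^{1/3}\tau,\qquad \eta=N^{1/6}|\tau|,\qquad a_N=N\phi(\beta)-\tfrac1{12}N\tau^4 .
\]
Smaller values of $\beta_N$ being covered by~\cite{DK26}, we assume that for some constant $\eta_0$,
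\begin{equation}\label{eq:range}
-N^{-1/3}\le\tau\le\eta_0N^{-1/6}.
\end{equation}
Let $T$ have the GOE Tracy--Widom law, let $g$ be an independent standard Gaussian, and let $d_2$ be the Wasserstein distance of order two.

\begin{thm}\label{thm:main}
Assume~\eqref{eq:range}. There is a constant $L=L(\eta_0)$ such that for all large $N$,
\begin{equation}\label{eq:comp}
\big\|F_N(\beta_N)-N\ln2-S_N(\beta_N)+\tfrac1{12}N\tau^4\big\|_2\le L+L|b|\big(\eta^{2/3}+N^{-1/100}\big).
\end{equation}
Suppose moreover that $\tau=o(N^{-1/6})$, and put $v_N=\frac16\ln N+\frac14b^2\var(T)$. Then
\begin{gather}
\var(F_N(\beta_N))=(1+o(1))\,v_N,\label{eq:var}\\
d_2\Big(F_N(\beta_N)-N\ln2-a_N+\tfrac1{12}\ln N,\ \sqrt{\tfrac16\ln N}\,g+\tfrac b2\,T\Big)=o(\sqrt{v_N}).\label{eq:law}
\end{gather}
\end{thm}

The condition $\tau=o(N^{-1/6})$ cannot be relaxed to $\tau=O(N^{-1/6})$, whatever centering and scaling are used.

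\begin{thm}\label{thm:sharp}
Suppose that $N^{1/6}\tau\to\eta_*\in(0,\infty)$. Then $\var(F_N(\beta_N))\asymp N^{1/3}$, and the sequence $(F_N(\beta_N)-N\ln2-a_N)/b$ is bounded in $L^2$. Each of its subsequential limits $G$ satisfies
\begin{equation}\label{eq:sharp}
\lim_{s\to\infty}\frac{\ln\E e^{sG}}{\ln\E e^{sT/2}}=1,
\qquad
\E e^{sG}\le e^{Ls-\eta_*^2s^2/12}\,\E e^{sT/2}\quad\text{for all }s>0,
\end{equation}
where $L=L(\eta_*)$. In particular, $G$ is not Gaussian and does not have the law of $c_1T+c_2$ for any $c_1>0$, $c_2\in\dR$.
\end{thm}

\begin{cor}\label{cor:iff}
Let $\beta_N\to1$ with $\limsup N^{1/6}(\beta_N-1)<\infty$, and standardize $F_N(\beta_N)$ to have mean zero and variance one. It converges in law to $g$ if and only if $(\beta_N-1)_+\ll N^{-1/3}\sqrt{\ln N}$. It converges in law to the standardization of $T$ if and only if
\[
N^{-1/3}\sqrt{\ln N}\ll\beta_N-1\ll N^{-1/6}.
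\]
\end{cor}

\begin{remark}
For $\tau=o(N^{-1/4})$, the limit laws in~\eqref{eq:law} are those of~\cite{DH26,CLSX26}, and the term $N\tau^4/12$ tends to zero. For $\tau\gg N^{-2/9}$ this term is larger than the fluctuations, so the spherical centering is no longer correct. To our knowledge, \eqref{eq:var} is new whenever $b\to\infty$.
\end{remark}

\begin{remark}
We do not prove that the limit in Theorem~\ref{thm:sharp} is unique, and we do not treat $N^{-1/6}\ll\tau\ll1$. At $\tau\asymp N^{-1/6}$ the variance has already reached the order found in~\cite{OAI26} for fixed $\beta>1$. The exponents $2/3$ and $1/100$ in~\eqref{eq:comp} have not been optimized.
\end{remark}

The next three subsections describe the tools. Throughout, $N$ is large. The letters $K,c$ denote positive universal constants, and $L$ denotes a constant depending on $\eta_0$ or $\eta_*$; their values vary. We write $N^{o(1)}$ for a deterministic bound that is $O(N^\eps)$ for every $\eps>0$. A probability is \emph{negligible} if it is $O(N^{-D})$ for every $D$. Both notions are uniform in all other parameters. The overlap of $x,x'\in\dR^N$ is $R(x,x')=x\cdot x'/N$.

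\subsection{The spherical model and the spectral edge}
Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $W$, and let $e_1$ be a unit eigenvector for $\lambda_1$. Define $\gamma_j\in[-2,2]$ by $\musc[\gamma_j,2]=j/N$, where $\musc$ is the semicircle law, and set
\[
\chi_j=N^{2/3}(\lambda_j-2),\qquad\bar\chi_j=N^{2/3}(\gamma_j-2)\asymp-j^{2/3}.
\]
By eigenvalue rigidity~\cite[Theorem 2.2]{EYY12}, there is $\ell=N^{o(1)}$ for which the event
\[
\Omega=\big\{|\chi_j-\bar\chi_j|\le\ell\min(j,N+1-j)^{-1/3}\text{ for all }j\big\}
\]
fails with negligible probability.

For a subspace $V$ of codimension $d$, let $W_V$ be the compression of $W$ to $V$. Write its eigenvalues in decreasing order as $2+N^{-2/3}\chi_j^V$, and put
\[
\Xi_V=1+d+\max_jj^{-1/4}|\chi^V_j-\bar\chi_j|,\qquad\Xi=\Xi_{\dR^N},\qquad\Xi_0=\Xi_{e_1^\perp}.
\]
Thus $\Xi_0$ depends only on $\lambda_2,\dots,\lambda_N$. By interlacing,
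\begin{equation}\label{eq:interlace}
\Xi_{V'}\le K(k+1)\,\Xi_V\quad\text{if $V'$ has codimension $k$ in $V$.}
\end{equation}

\begin{lem}\label{lem:sphere}
We have $\sup_N\|\Xi\|_p<\infty$ for every $p<\infty$, and $\|S_N(1)-N/4\|_4\le N^{o(1)}$. For $1-N^{-1/3}\le\beta\le3$,
\[
\big\|S_N(\beta)-N\phi(\beta)-\tfrac b2\chi_1-\big(S_N(1)-\tfrac N4\big)\big\|_4\le K\ln(3+b).
\]
\end{lem}

We will also use the following known results. First, $\chi_1\to T$ in law~\cite{TW96}. As $x\to\infty$, we have $\ln\pr(T>x)\sim-\frac23x^{3/2}$ and $\ln\pr(T<-x)\sim-x^3/24$~\cite{RRV11}. Next, by~\cite[Theorem 1.1]{JKOP}, if $b=\kappa\sqrt{\ln N}$ with $\kappa\ge0$ fixed, then
\begin{equation}\label{eq:JKOP}
\frac{S_N(\beta)-N\phi(\beta)+\frac1{12}\ln N}{\sqrt{\frac16\ln N}}\longrightarrow g+\sqrt{\tfrac32}\,\kappa T\quad\text{in law.}
\end{equation}
Finally, $\var(S_N(1))=\frac16\ln N+O(1)$ by~\cite{DH26}.

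\subsection{Cavity method and a mixed spherical model}
Write $S=S_N(\beta)$ and
\[
X=\ln\Big(2^{-N}\sum_{\sigma\in\Sigma_N}e^{\beta H(\sigma)}\Big)=F_N(\beta)-N\ln2+\tfrac\beta2\tr W .
\]
Note that $\|\tr W\|_2=\sqrt2$. With new independent standard Gaussians $g_{ijkl}$, define
\[
H_4(x)=\frac1{\sqrt{6N^3}}\sum_{i,j,k,l}g_{ijkl}x_ix_jx_kx_l,
\qquad
Y=\ln\int e^{\beta H+H_4-N/12}d\mu .
\]
The covariance of $H_4$ is $N\xi(R)$, where $\xi(r)=r^4/6$. The reason for this choice is that the overlap of two uniform points has rate function $r^2/2+r^4/12+\cdots$ on the cube and $r^2/2+r^4/4+\cdots$ on the sphere.

We pass from $X$ to $Y$ by replacing the Ising spins with Gaussian ones, one at a time, while switching on $H_4$. In the cavity expansion of each step, all terms of degree at most four in the overlaps cancel. The overlaps turn out to be $O(\rho)$, where
\[
t=\max(\tau,N^{-3/10}),\qquad\rho=t+N^{-11/100}\,t^{1/2}.
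\]
These parameters satisfy
\begin{equation}\label{eq:rho}
N^{-0.26}\le\rho\le LN^{-1/6},\qquad
N\rho^5\le L\sqrt N\rho^2\le L+L|b|\big(\eta+N^{-1/20}\big).
\end{equation}
For $s,M>0$ let $f_{s,M}(u)=(e^{-su}+1/M)^{-1}$. This bounded function increases to $e^{su}$ as $M\to\infty$.

\begin{prop}\label{prop:cavity}
Assume~\eqref{eq:range}.

\textup{I.} For $|a|\le N$, we have $\|X-S-a\|_2\le\|Y-S-a\|_2+L(1+\sqrt N\rho^2)$.

\textup{II.} If $N^{1/6}\tau\to\eta_*>0$, then for fixed $s,M>0$,
\[
\E f_{s,M}\Big(\frac{X-a_N}b\Big)\le e^{Ls}\,\E f_{s,M}\Big(\frac{Y-a_N}b\Big)+o(1),
\]
and the same holds with $X$ and $Y$ exchanged. Here $L$ does not depend on $s$ or $M$.
\end{prop}

\subsection{Free energy of the mixed model}
For $\tau>0$ let $q=1-1/\beta$. The upper bound on $Y$ is a form of Guerra's replica symmetric bound~\cite{Gue01}. Let $W'$ be an independent copy of $W$. Let $S'$ be the spherical free energy with $\beta W$ replaced by $\beta W+\sqrt{2/3}\,qW'$. It has the law of $S_N(\beta')$, where $\beta'^2=\beta^2+2q^2/3$.

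The process $H_4+\sqrt{Nq^4/6}\,g$ has covariance $N(R^4+q^4)/6$. This dominates $Nq^2R^2/3$, which is the covariance contributed by $W'$. Kahane's convexity inequality~\cite{Kah85} says that increasing the covariance of a centered Gaussian process $\Gamma$ decreases $\E\Phi(\int e^{\Gamma-\E\Gamma^2/2})$ for concave $\Phi$. Hence
\begin{equation}\label{eq:kahane}
\E\Big[f\big(Y+\sqrt{Nq^4/6}\,g\big)\,\Big|\,W\Big]\le\E\Big[f\big(S'-\tfrac16Nq^2+\tfrac1{12}Nq^4\big)\,\Big|\,W\Big]
\end{equation}
whenever $f$ is Lipschitz and $z\mapsto f(\ln z)$ is concave. Since $d\phi/d(\beta^2)=(1-q^2)/4$,
\begin{equation}\label{eq:center}
N\phi(\beta')-\tfrac16Nq^2+\tfrac1{12}Nq^4=a_N+O(N\tau^5),\qquad N\tau^5=\eta^4b .
\end{equation}

The matching lower bound is constructive. We start along $e_1$ and take orthogonal steps of geometrically decreasing length. Each step cancels the external field created by the previous one. We then integrate over a band around the endpoint. Successive Gaussian conditioning of this kind goes back to Bolthausen~\cite{Bol14}, and the use of bands follows Subag~\cite{Sub24}; see also~\cite{HS23}. What we need from the construction is an error smaller than the contribution $b\chi_1/2$ of the top eigenvalue.

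\begin{prop}\label{prop:mixed}
Assume~\eqref{eq:range}.

\textup{I.} If $\tau\ge N^{-3/10}$ and $0<\theta\le1/2$, then on $\Omega$,
\[
\E[Y\,|\,W]\ge a_N+\tfrac b2\big(\chi_1-\theta|\chi_1|\big)-Lb\big((\eta^2+\theta)\,\Xi_0+\eta^4/\theta\big)-N^{o(1)}.
\]

\textup{II.} We have $\|Y-S+\frac1{12}N\tau^4\|_2\le L+L|b|(\eta^{2/3}+N^{-1/100})$.
\end{prop}

\section{Proofs}
We first deduce the main results from Lemma~\ref{lem:sphere} and the two propositions.

\subsection{Proof of Theorem~\ref{thm:main}}
The bound~\eqref{eq:comp} follows from Proposition~\ref{prop:cavity}~I, Proposition~\ref{prop:mixed}~II and~\eqref{eq:rho}. Let
\[
G_N=\big(S_N(1)-\tfrac N4+\tfrac1{12}\ln N\big)\big/\sqrt{\tfrac16\ln N}.
\]
If $\eta\to0$, then~\eqref{eq:comp} and Lemma~\ref{lem:sphere} give
\begin{equation}\label{eq:decomp}
\Big\|F_N(\beta_N)-N\ln2-a_N+\tfrac1{12}\ln N-\sqrt{\tfrac16\ln N}\,G_N-\tfrac b2\chi_1\Big\|_2=o(\sqrt{v_N}).
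\end{equation}
We know that $G_N\to g$ in law and $\var(G_N)\to1$. It follows that $\E G_N\to0$ and that $G_N^2$ is uniformly integrable. So is $\chi_1^2$, because $|\chi_1|\le K\Xi$.

It suffices to consider subsequences along which $b/\sqrt{\ln N}\to\kappa\in[0,\infty]$. If $\kappa<\infty$, then~\eqref{eq:JKOP} and Lemma~\ref{lem:sphere} show that $G_N+\sqrt{3/2}\,\kappa\chi_1\to g+\sqrt{3/2}\,\kappa T$ in law. If $\kappa=\infty$, we use $\chi_1\to T$ instead. In both cases, by~\eqref{eq:decomp}, the two variables in~\eqref{eq:law} have the same limit law after division by $\sqrt{v_N}$, and their squares are uniformly integrable. This proves~\eqref{eq:law}, and~\eqref{eq:var} follows.\qed

\subsection{Proof of Theorem~\ref{thm:sharp} and Corollary~\ref{cor:iff}}
Here $b\asymp N^{1/6}$. By~\eqref{eq:comp}, Proposition~\ref{prop:mixed}~II and Lemma~\ref{lem:sphere}, both $(X-a_N)/b$ and $(Y-a_N)/b$ are bounded in $L^2$. Pass to a subsequence along which they converge in law to $G$ and $G'$. Letting $N\to\infty$ and then $M\to\infty$ in Proposition~\ref{prop:cavity}~II gives
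\[
e^{-Ls}\,\E e^{sG'}\le\E e^{sG}\le e^{Ls}\,\E e^{sG'}.
\]
It is therefore enough to prove~\eqref{eq:sharp} for $G'$.

For the upper bound take $f(u)=f_{s,M}((u-a_N)/b)$. Then $f(\ln z)$ is an increasing concave function of $z^{s/b}$, so it is concave in $z$ once $b\ge s$. By Lemma~\ref{lem:sphere}, $(S'-N\phi(\beta'))/b\to T/2$ in law. Thus~\eqref{eq:kahane} and~\eqref{eq:center} give
\[
\E f_{s,M}\big(G'+\eta_*g/\sqrt6\big)\le\E f_{s,M}(T/2+L),
\]
with $g$ independent of $G'$. Letting $M\to\infty$ proves the inequality in~\eqref{eq:sharp}.

For the lower bound choose $M_0\ge1$ with $\pr(\Xi_0\le M_0,\,|\chi_1|\le M_0)\ge1/2$ for all large $N$. The GOE eigenvalue density shows that, given $\lambda_2,\dots,\lambda_N$, the density $\varrho$ of $\chi_1$ on $(\chi_2,\infty)$ satisfies
\[
(\ln\varrho)'(\zeta)=\sum_{j\ge2}\frac1{\zeta-\chi_j}-N^{1/3}-\frac{\zeta}{2N^{1/3}}
\ge-\sqrt{\zeta_+}-K\Xi_0-\frac{\zeta}{2N^{1/3}}.
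\]
The inequality is the deterministic estimate~\eqref{eq:theta} below with $V=e_1^\perp$, extended to smaller $\zeta$ by monotonicity of the sum. Fix $x\ge M_0$ and translate $\chi_1$ by $x$. We find that the event
\[
\mathcal A_N=\Omega\cap\{\Xi_0\le M_0,\ \chi_1\ge x-M_0\}
\]
has probability at least $\exp(-\frac23x^{3/2}-Kx)$ for large $N$.

For fixed $\theta$, Proposition~\ref{prop:mixed}~I shows that the conditional mean of $(Y-a_N)/b$ given $\mathcal A_N$ is at least $(1-\theta)x/2-L_\theta$, with $L_\theta$ independent of $x$. By uniform integrability, this passes to any joint limit of $(Y-a_N)/b$ and $\one_{\mathcal A_N}$. Jensen's inequality now gives
\[
\ln\E e^{sG'}\ge\tfrac12(1-\theta)sx-L_\theta s-\tfrac23x^{3/2}-Kx .
\]
Take $x=s^2/4$, let $s\to\infty$, and then let $\theta\to0$. The result is $\liminf s^{-3}\ln\E e^{sG'}\ge1/24$. The right tail of $T$ gives $\ln\E e^{sT/2}\sim s^3/24$, so~\eqref{eq:sharp} is proved.

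The cubic growth shows that $G$ is neither constant nor Gaussian. Since this holds for every subsequential limit, $\var(F_N)\asymp b^2$. If $G$ had the law of $c_1T+c_2$ with $c_1>0$, the first part of~\eqref{eq:sharp} would force $c_1=1/2$. The second part would then give $c_2\le L-\eta_*^2s/12$ for all $s>0$, which is impossible.

For the corollary, pass to subsequences. Use~\cite[Theorem 1.1]{DK26} when $\tau\le-N^{-1/3}$, and Theorems~\ref{thm:main} and~\ref{thm:sharp} otherwise. For $0<\kappa<\infty$, the right tail of $g+\kappa T$ shows that it is not Gaussian, and its left tail shows that it is not of the form $c_1T+c_2$ with $c_1>0$.\qed

\subsection{Proof of Lemma~\ref{lem:sphere}}
We begin with the moments of $\Xi$. Let $n(x)=\#\{j:\chi_j>x\}$ and $\bar n(x)=N\musc(2+xN^{-2/3},\infty)$. We claim that
\begin{equation}\label{eq:count}
\|n(x)-\bar n(x)\|_p\le K_p\big(1+\sqrt{\bar n(x)}\big).
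\end{equation}
For the GUE this holds because the count is a sum of independent Bernoulli variables~\cite{HKPV06}, with mean $\bar n(x)+O(1)$~\cite{GT05}. To pass to the GOE, merge the spectra of independent GOE matrices of sizes $N$ and $N+1$, both with off-diagonal variance $1/N$. The even-numbered points form a GUE spectrum of size $N$~\cite{FR01}. So the sum of the two GOE counts is within one of twice the GUE count. The means of the two GOE counts differ by at most one, by interlacing. Now~\eqref{eq:count} follows from their independence and Jensen's inequality.

Let $1\le j,s\le N^{1/10}$. There are three ways to have $|\chi_j-\bar\chi_j|>sj^{1/4}$.
\begin{itemize}
\item If $\chi_j<x=\bar\chi_j-sj^{1/4}$, then $\bar n(x)-n(x)\ge csj^{1/4}|x|^{1/2}$. Here $1\le\bar n(x)\le K|x|^{3/2}$ and $|x|\le Ksj^{2/3}$.
\item If $\chi_j>x=\bar\chi_j+sj^{1/4}$ and $sj^{1/4}\le2|\bar\chi_j|$, then $n(x)-\bar n(x)\ge csj^{7/12}$ and $\bar n(x)\le j$.
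\item Otherwise $\chi_1>sj^{1/4}/2$. Here we use $\pr(\chi_1>x)\le Ke^{-cx^{3/2}}$ for $0<x\le N^{2/3}$~\cite{LR10}.
\end{itemize}
In each case the probability is at most $K_p(s^{3/4}j^{1/12})^{-p}$, which is summable in $j$ for large $p$. On $\Omega$, the indices $j>N^{1/10}$ contribute at most one to the maximum defining $\Xi$, and $\Xi\le1+\ell$. Off $\Omega$ we use $\Xi\le KN(1+\|W\|)$. Hence all moments of $\Xi$ are bounded.

Since $|S_N(\beta)|\le\beta N\|W\|$, the complement of $\Omega$ does not affect the other assertions of Lemma~\ref{lem:sphere}. They follow from the case $V=\dR^N$ of the next lemma. Let $\mu_V$ be the uniform probability measure on $\dS\cap V$, and let $S_V(\beta)=\ln\int e^{\beta H}d\mu_V$.

\begin{lem}\label{lem:integral}
On $\Omega$ the following holds for every subspace $V$ of codimension $d\le\ln^2N$. There is a number $A_V$ with $|A_V|\le N^{o(1)}$ such that, for all $1-N^{-1/3}\le\beta\le3$,
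\[
\big|S_V(\beta)-N\phi(\beta)-\tfrac b2\chi_1^V-A_V\big|\le K\,\Xi_V^4\ln(3+b).
\]
For $0\le\beta\le1$ we have $S_V(\beta)\le N\phi(\beta)+N^{o(1)}$.
\end{lem}

\begin{proof}
Write $z=2+\zeta N^{-2/3}$ and $\Theta_V(\zeta)=\sum_j(\zeta-\chi_j^V)^{-1}-N^{1/3}$. Put $\zeta_V=K_0\Xi_V^2$ with $K_0$ large, and let $z_V$ be the corresponding value of $z$. For $\zeta\ge\zeta_V$ we have $\zeta-\chi_j^V\ge c(\zeta+j^{2/3})$. Replacing each $\chi_j^V$ by $\bar\chi_j$ therefore changes $\Theta_V$ by at most $K\Xi_V\sum_jj^{1/4-4/3}\le K\Xi_V$. The function $\msc(z)=\int(z-x)^{-1}d\musc(x)$ satisfies $0\le\msc(2+u)-1+\sqrt u\le u$ for $u\ge0$. Comparing sums with integrals, we get for $\zeta\ge\zeta_V$
\begin{equation}\label{eq:theta}
-K\Xi_V\le\Theta_V(\zeta)+\sqrt\zeta\le K\Xi_V+\zeta N^{-1/3},
\qquad
\sum_j(\zeta-\chi_j^V)^{-2}\le K\zeta^{-1/2}.
\end{equation}
These bounds do not use $\Omega$, and $K$ does not depend on $K_0$. On $\Omega$ we have $\Xi_V\le N^{o(1)}$. So we may fix $K_0$ such that
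\begin{equation}\label{eq:zetaV}
-K\Xi_V\le\Theta_V(\zeta_V)\le-10,\qquad 2\sum_j(\zeta_V-\chi_j^V)^{-2}\le1 .
\end{equation}
On $\Omega$, interlacing also gives $|\chi_j^V-\bar\chi_j|\le N^{o(1)}\min(j,N+1-j)^{-1/3}$. Consequently,
\begin{equation}\label{eq:logdet}
\Big|\ln\det(z-W_V)-N\int\ln(z-x)\,d\musc(x)\Big|\le N^{o(1)}\qquad(z_V\le z\le2N).
\end{equation}
The integral equals $u^2/2-\ln u$ when $z=u+1/u$ with $0<u\le1$.

For $\zeta>\chi_1^V$, let $P_\zeta$ be the density of $\sum_jg_j^2/(\zeta-\chi_j^V)-N^{1/3}$, where the $g_j$ are independent standard Gaussians. The first two summands already give $P_\zeta\le\zeta-\chi_2^V$. Write the Gaussian measure with covariance $(z-W_V)^{-1}$ in polar coordinates, and evaluate at squared radius $N\beta$. For every $\beta>0$, this yields
\begin{equation}\label{eq:polar}
S_V(\beta)=N\big(\beta-\tfrac34-\tfrac12\ln\beta\big)+\big(1+\tfrac d2\big)\ln\beta+A(\zeta)+\tfrac12b\zeta+\ln P_\zeta(b),
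\end{equation}
where, with $n=N-d$,
\[
A(\zeta)=\ln\frac{2^{n/2}\Gamma(n/2)e^{N/2}}{N^{n/2-1/3}}+\frac N4+\frac N2(z-2)-\frac12\ln\det(z-W_V).
\]
Note that $A'=-\Theta_V/2$. We set $A_V=A(\zeta_V)$. Stirling's formula and~\eqref{eq:logdet} give $|A_V|\le N^{o(1)}$.

Let $b\ge-1$. For the lower bound take $\zeta=\zeta_V$. By~\eqref{eq:zetaV} and Chebyshev's inequality, the variable $\sum_{j\ge2}g_j^2/(\zeta_V-\chi_j^V)-N^{1/3}$ lies in $[-K\Xi_V,-2]$ with probability at least $1/2$. Integrating over $g_1$, we obtain
\[
P_{\zeta_V}(b)\ge c\,(b+K\Xi_V)^{-1/2}\exp\big(-\tfrac12(\zeta_V-\chi_1^V)(b+K\Xi_V)\big).
\]
Inserting this in~\eqref{eq:polar} proves the lower bound.

For the upper bound take $\zeta'=\chi_1^V+1/(2+b)$, so that $P_{\zeta'}\le K\Xi_V$. Let $J=\lceil K\Xi_V^3\rceil$ with $K$ large. For $j>J$ and $\zeta'\le\zeta\le\zeta_V$ we have $\zeta-\chi_j^V\ge cj^{2/3}$. Hence
\[
\Theta_V(\zeta)\le\frac J{\zeta-\chi_1^V}+\Theta_V(\zeta_V)+K\Xi_V^2\sum_{j>J}j^{-4/3}\le\frac J{\zeta-\chi_1^V}+K\Xi_V .
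\]
Integration gives $A(\zeta')\le A_V+K\Xi_V^4\ln(3+b)$, and the upper bound follows.

Finally, let $\beta\le1$. The case $\beta\le1/N$ is trivial. If $\beta>1/N$ and $\beta+1/\beta\ge z_V$, use~\eqref{eq:polar} and~\eqref{eq:logdet} with $z=\beta+1/\beta$. In the remaining case $N(1-\beta)^3\le N^{o(1)}$, and we use~\eqref{eq:polar} with $z=z_V$.
\end{proof}

\subsection{Ingredients for the proofs of the propositions}\label{sec:ingredients}
We need a bound on the overlap in every model between $X$ and $Y$. As in~\cite{DH26}, we average over the eigenvectors of $W$. As in~\cite{CLSX26}, the cubic decay comes from the spherical free energies at $\beta(1\pm r)$. For $0\le r\le1$, let
\[
\Psi_\beta(r)=\phi(\beta(1+r))+\phi(\beta(1-r))-2\phi(\beta).
\]

\begin{cor}\label{cor:pair}
Assume~\eqref{eq:range}, fix $W\in\Omega$, and let $V$ have codimension at most $\ln^2N-1$. Let $(x,x')$ be a uniformly rotated pair in $\dS\cap V$ with $|R(x,x')|=r$. Then
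\begin{equation}\label{eq:pair}
\ln\E_{x,x'}e^{\beta H(x)+\beta H(x')}\le2N\phi(\beta)+N\Psi_\beta(r)+N^{o(1)}\big(1+N^{1/3}(|\tau|+r)\big).
\end{equation}
Moreover,
\begin{equation}\label{eq:Psi}
\Psi_\beta(r)\le-\tfrac12\ln(1-r^2)+\frac KN,
\qquad
\Psi_\beta(r)\le\frac{r^2}2-\frac{r^3}{12}+K\big(|\tau|r^2+|\tau|^3\big).
\end{equation}
\end{cor}

\begin{proof}
We have $H(x)+H(x')=(1+r)H(w)+(1-r)H(w')$, where $w,w'\in\dS\cap V$ are the orthogonal vectors proportional to $x\pm x'$. Apply Lemma~\ref{lem:integral} first to $w'$ in $V\cap w^\perp$ and then to $w$. This proves~\eqref{eq:pair}.

The first bound in~\eqref{eq:Psi} holds because $\phi(u)\le u-\frac34-\frac12\ln u$ for all $u>0$, with equality up to $O(1/N)$ at $u=\beta$. For the second, write $\phi(u)=u^2/4-\psi(u)$. The function $\psi$ is nondecreasing and vanishes on $[0,1]$. For $0\le u\le1$,
\[
\psi(1+u)=\frac12\int_0^u\frac{s^2}{1+s}\,ds\in\Big[\frac{u^3}{12},\frac{u^3}6\Big].
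\]
Thus $\Psi_\beta(r)\le\beta^2r^2/2-(r-2|\tau|)_+^3/12+|\tau|^3/3$, which suffices.
\end{proof}

We now define the intermediate models. Let $\gamma$ be the standard Gaussian law conditioned on $N^{-20}\le|u|\le\ln N$. Fix $1\le k\le N$, $\iota\in\{0,1\}$ and $\eps\in[0,1]$. Let $y\in\dR^N$ have independent coordinates, with law $\gamma$ for $i<k$ and uniform on $\{\pm1\}$ for $i>k$. Let $y_k=\eps\omega$, where $\omega$ is uniform on $\{\pm1\}$ if $\iota=0$ and has law $\gamma$ if $\iota=1$. Set
\begin{equation}\label{eq:hybrid}
\sigma=\frac{\sqrt N\,y}{|y|},\qquad\alpha=\frac{k-1+\iota\eps^2}N,\qquad
Z=\E_\sigma\exp\Big(\beta H(\sigma)+\sqrt\alpha H_4(\sigma)-\frac{\alpha N}{12}\Big).
\end{equation}
Below, $\la\cdot\ra$ averages independent replicas $y^l$, with corresponding $\sigma^l$, from the Gibbs measure of this model. It also averages independent replicas $x^i$ from the spherical Gibbs measure $e^{\beta H-S}d\mu$.

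\begin{lem}\label{lem:overlap}
Assume~\eqref{eq:range}. Outside an event of negligible probability under $\E\la\cdot\ra$,
\[
|R(\sigma^1,\sigma^2)|\le L\rho,\qquad|R(\sigma^1,x^1)|\le L\rho,\qquad\big||y^1|^2/N-1\big|\le\rho,\qquad|x^1_k|\le\ln N .
\]
The first bound also holds if $Z$ is defined with $\sigma$ uniform on $\dS$ and any $\alpha\in[0,1]$.
\end{lem}

\begin{proof}
\emph{Step 1: the overlap without Gibbs weights.} We show that two independent copies of $\sigma$ satisfy
\begin{equation}\label{eq:prior}
\pr(|R|\ge r)\le\exp\big(-N(r^2/2+\alpha r^4/8)+N^{o(1)}\big),\qquad0\le r\le1 .
\end{equation}
If either vector is uniform on $\dS$, this follows from the density of $R$, which is proportional to $(1-r^2)^{(N-3)/2}$.

In the model~\eqref{eq:hybrid} we have $N^{-20}\le|y|\le N$. So $R\ge r$ implies
\[
y\cdot y'\ge\tfrac r2\big(s|y|^2+|y'|^2/s\big)-1
\]
for some $s$ in a fixed set of $N^K$ positive numbers. Apply the exponential Markov inequality with parameter $\vartheta=r+r^3/3$. Since $r\le\vartheta\le\operatorname{artanh}r$, each Ising coordinate contributes a factor of at most
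\[
e^{-\vartheta r}\cosh\vartheta\le e^{-r^2}\cosh r\le e^{-r^2/2}.
\]
Each Gaussian coordinate contributes at most $((1+\vartheta r)^2-\vartheta^2)^{-1/2}$. With $u=r^2$,
\[
(1+\vartheta r)^2-\vartheta^2\ge1+u+u^2+\tfrac59u^3\ge1+u+\tfrac34u^2+\big(e^{5/4}-\tfrac{11}4\big)u^3\ge e^{u+u^2/4}.
\]
The last step holds because $e^{u+u^2/4}$ has nonnegative Taylor coefficients. The conditioning in $\gamma$ and the $k$th coordinate together cost at most $e^{K\ln^2N}$. This proves~\eqref{eq:prior}.

\emph{Step 2: moments given the spectrum $\Lambda$.} Rotation invariance gives $\E[Z\,|\,\Lambda]=e^S$. In the second moment, $H_4$ contributes $e^{\alpha NR^4/6}$. Split the range of $|R|$ into intervals of length $1/N$, and use~\eqref{eq:pair} and~\eqref{eq:prior}. On $\Omega$, the interval at $r$ contributes to $e^{-2N\phi(\beta)}\E[Z^2\,|\,\Lambda]$ at most
\[
\exp\Big(N\big(\Psi_\beta(r)-r^2/2+r^4/24\big)+N^{1/3+o(1)}(t+r)\Big).
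\]
Let $K_1$ be a large constant. We use the first bound in~\eqref{eq:Psi} for $r\le K_1t$, and the second for $r\ge K_1t$. On $\Omega$ this gives
\begin{equation}\label{eq:second}
\E[Z^2\,|\,\Lambda]\le e^{2N\phi(\beta)+\cD},
\qquad
\E\big[Z^2\la\one_{|R|\ge r}\ra\,\big|\,\Lambda\big]\le e^{2N\phi(\beta)-Nr^3/40}\quad(r\ge K_1t),
\end{equation}
where $\cD=KNt^4+N^{1/3+o(1)}t$. We may assume $\cD\ge N^{1/30}$ and, by Lemma~\ref{lem:integral}, that $|S-N\phi(\beta)|\le\cD$ on $\Omega$. Note that $\cD=o(Nt^3)$.

\emph{Step 3: the lower tail of $Z$.} We use a convexity argument of Talagrand~\cite{Tal11}. By the Paley--Zygmund inequality, $\Omega\cap\{\ln Z\ge N\phi(\beta)-2\cD\}$ has probability at least $e^{-4\cD}$. By~\eqref{eq:second}, the part of this event on which $\la\one_{|R|\ge K_1t}\ra>1/N$ has probability at most $e^{-cNt^3}$.

Now $\ln Z$ is a convex function of the underlying standard Gaussians, and $|\nabla\ln Z|^2\le KN\la R^2\ra$. We have thus found a set of probability at least $e^{-5\cD}$ on which
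\[
\ln Z\ge N\phi(\beta)-2\cD,\qquad|\nabla\ln Z|^2\le KNt^2 .
\]
By Gaussian concentration, the distance to this set exceeds $K\sqrt\cD$ with probability at most $e^{-\cD}$. Convexity then gives, outside an event of negligible probability,
\begin{equation}\label{eq:lowertail}
\ln Z\ge N\phi(\beta)-2\cD-K\sqrt{Nt^2\cD}\ge N\phi(\beta)-LN\rho^3 .
\end{equation}
Here we used $\sqrt{Nt^2\cD}\le KNt^3+N^{2/3+o(1)}t^{3/2}$ and $N\rho^3\ge Nt^3+N^{0.67}t^{3/2}$.

\emph{Step 4: conclusion.} The first bound follows from~\eqref{eq:second} and~\eqref{eq:lowertail}. The second is proved in the same way, with $Ze^S$ in place of $Z^2$. The event $\mathcal B=\{||y|^2/N-1|>\rho\}$ has probability at most $2e^{-cN\rho^2}$ under the law of $y$. Hence $\E[Z\la\one_{\mathcal B}\ra\,|\,\Lambda]\le2e^{S-cN\rho^2}$, and~\eqref{eq:lowertail} gives the third bound. The last bound holds because $x^1$ is uniform on $\dS$ under $\E\la\cdot\ra$.
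\end{proof}

\subsection{Proof of Proposition~\ref{prop:cavity}}
Write $X_{k,\iota}(\eps)=\ln Z$ for the model~\eqref{eq:hybrid}, and set $X_0=X$ and $X_k=X_{k,1}(1)$. Then $X_{k,0}(1)=X_{k-1}$ and $X_{k,0}(0)=X_{k,1}(0)$.

The last model satisfies $\|X_N-Y\|_2=o(1)$. To see this, represent $\mu$ as the law of a normalized standard Gaussian vector. By rotation invariance, the expected Gibbs mass of the set removed by the conditioning in $\gamma$ equals its Gaussian mass, which is $O(N^{-19})$. So $|X_N-Y|\le K/N$ outside an event of probability $O(N^{-18})$. On that event we use the crude bound $\|\sup_\dS|\beta H+H_4|\|_4\le KN^{5/2}$.

\begin{lem}\label{lem:step}
Let $\varsigma\in\{0,1\}$. Let $f$ be smooth, with $|f'(0)|\le2N$ and $f_*:=\max_{2\le j\le24}\|f^{(j)}\|_\infty\le2$. For fixed $k$, put
\[
\varphi_\iota(\eps)=\E f(X_{k,\iota}(\eps)-\varsigma S),
\qquad
B=\sup_{\iota,\eps}\E|f'(X_{k,\iota}(\eps)-\varsigma S)|+f_*+N^{-2}.
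\]
Then any two of the values $\varphi_\iota(\eps)$ differ by at most $B$, and
\begin{equation}\label{eq:step}
|\varphi_1(1)-\varphi_0(1)|\le L(\rho^5+N^{-1})B+L\varsigma\rho^4 .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: derivatives.} Let $C_\eps(y^l,y^{l'})$ and $C_\eps(y^l,x^i)$ be the covariances of the exponents of the indicated replicas. Let $r_{ll'}$ and $\tilde r_{li}$ be the corresponding overlaps at $\eps=0$, and put $\kappa_l^2=N/\sum_{j\ne k}(y_j^l)^2$. Then
\begin{gather}
C_\eps(y^l,y^{l'})=N\Big(\frac{\beta^2}2R_\eps^2+\frac\alpha6R_\eps^4\Big),
\quad
R_\eps=\frac{r_{ll'}+\eps^2\kappa_l\kappa_{l'}\omega_l\omega_{l'}/N}{\sqrt{(1+\eps^2\kappa_l^2\omega_l^2/N)(1+\eps^2\kappa_{l'}^2\omega_{l'}^2/N)}},\label{eq:Cyy}\\
C_\eps(y^l,x^i)=\frac{N\beta^2}2\,\frac{(\tilde r_{li}+\eps\kappa_l\omega_lx_k^i/N)^2}{1+\eps^2\kappa_l^2\omega_l^2/N}.\label{eq:Cyx}
\end{gather}
For replicas $y^1,\dots,y^v$ and $x^1,\dots,x^w$, let
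\[
\cC=\sum_{l<l'}C_\eps(y^l,y^{l'})+\sum_{l,i}C_\eps(y^l,x^i).
\]
Expand $e^{-\cC}\partial_\eps^je^{\cC}$ as a polynomial in the derivatives of the individual covariances. Let $P_{j,v,w}$ be the sum of those monomials in which all $v+w$ replicas occur. With $Z'=e^S$ and $\Phi(Z,Z')=f(\ln Z-\varsigma\ln Z')$, we have for $1\le j\le12$
\begin{equation}\label{eq:ibp}
\varphi_\iota^{(j)}(\eps)=\sum_{v\ge1,\ v+w\le2j}\frac1{v!\,w!}\,\E\Big[Z^vZ'^w\,\partial_1^v\partial_2^w\Phi(Z,Z')\,\la P_{j,v,w}\ra\Big].
\end{equation}
This follows by induction on $j$ from Gaussian integration by parts. Each derivative either acts on a covariance factor already present, or adds a factor $\partial_\eps C_\eps$ joining two distinct replicas, each of them old or new. Diagonal terms are cancelled by the term $-\alpha N/12$ in~\eqref{eq:hybrid}.

The factor in front of $\la P_{j,v,w}\ra$ is a fixed linear combination of $f',\dots,f^{(v+w)}$. If $w\ge1$, it does not involve $f'$, and it vanishes when $\varsigma=0$.

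All derivatives of the covariances that occur are bounded by $N^K$, as is the $L^2$ norm of $f'(\ln Z-\varsigma S)$. At a cost of $O(N^{-10})$, we may therefore assume that all replicas satisfy the bounds of Lemma~\ref{lem:overlap}. Then $|r_{ll'}|$, $|\tilde r_{li}|$ and $|\kappa_l-1|$ are at most $L\rho$.

As a function of $\eps^2$, the covariance~\eqref{eq:Cyy} has first derivative $O(\rho\ln^2N)$. For $m\ge2$ its $m$th derivative is $O(N^{1-m}(1+\omega_l^2+\omega_{l'}^2)^m)$. Since $\ln^2N\le N\rho^2$, formula~\eqref{eq:Cyx} gives
\begin{equation}\label{eq:cross}
|\partial_\eps^mC_\eps(y^l,x^i)|\le L(\rho|\omega_l|)^m(1+|x_k^i|),\qquad1\le m\le12 .
\end{equation}
Thus both kinds of covariance satisfy $|\partial_\eps^mC_\eps|\le L(\sqrt\rho\ln^2N)^m$. By~\eqref{eq:ibp},
\[
|\varphi_\iota'|\le B/2,\qquad|\varphi_\iota^{(12)}|\le L\rho^6(\ln N)^{24}B\le\rho^5B .
\]
The first bound proves the first assertion. By the second, it remains to compare the Taylor polynomials of degree $11$ at $\eps=0$.

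\emph{Step 2: terms of degree at most three.} At $\eps=0$, the $\omega_l$ are independent of each other and of everything else, and have their original law. All other variables have the same law for $\iota=0$ and $\iota=1$. We average over the $\omega_l$ first. Fixed moments of $\gamma$ differ from Gaussian moments by $O(N^{-20})$, so for $\iota=1$ we may treat the $\omega_l$ as standard Gaussians.

Terms containing a second or higher derivative of~\eqref{eq:Cyy} in $\eps^2$ contribute $O(B/N)$. Up to this error, we may replace $C_\eps(y^l,y^{l'})-C_0(y^l,y^{l'})$ by $\eps^2U_{ll'}$, where, with $r=r_{ll'}$,
\[
U_{ll'}=\Big(\beta^2r+\frac{2(k-1)}{3N}r^3\Big)\Big(\kappa_l\kappa_{l'}\omega_l\omega_{l'}-\frac r2\big(\kappa_l^2\omega_l^2+\kappa_{l'}^2\omega_{l'}^2\big)\Big)+\frac\iota6r^4 .
\]
Assign degree one to each $r_{ll'}$. Assign degree $m$ to $\partial_\eps^mC_\eps(y^l,x^i)|_{\eps=0}$, which is $\omega_l^m$ times a quantity not depending on $\omega$. In every monomial, the power of each $\omega_l$ is then at most the degree. The two laws of $\omega$ have the same first three moments, so the terms of degree at most three agree for $\iota=0$ and $\iota=1$.

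The coordinates $x_k^i$ have bounded moments. By~\eqref{eq:cross}, the remaining terms with $w\ge1$ contribute at most $L\varsigma\rho^4$. The terms with $w=0$ and degree at least five contribute at most $L\rho^5B$.

\emph{Step 3: terms of degree four with $w=0$.} If such a monomial uses the term $\frac{2(k-1)}{3N}r^3$, then each $\omega_l$ has power at most two in it, so it agrees for $\iota=0$ and $\iota=1$. In the others we replace $\beta$ and $\kappa_l$ by one, at a cost of $L\rho^5B$.

Let $\mathsf R$ be the symmetric $v\times v$ matrix with off-diagonal entries $r_{ll'}$ and zero diagonal. Let $\mathsf D$ be diagonal, with $\mathsf D_{ll}=\sum_{l'\ne l}r_{ll'}^2$. The terms left to compare are the monomials of degree four, involving all $v$ indices, in the power series
\[
\mathcal G_\iota=\E_\omega\exp\Big(\tfrac12\,\omega\cdot(\mathsf R-\mathsf D)\omega+\tfrac\iota6\sum_{l<l'}r_{ll'}^4\Big).
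\]
Let $c_3$ and $c_4$ be the sums, over all triangles and all four-cycles on $\{1,\dots,v\}$, of the product of the $r_{ll'}$ along the cycle. For Ising $\omega$, use $e^{r\omega\omega'}=\cosh r\,(1+\omega\omega'\tanh r)$. Up to degree four this gives
\[
\ln\mathcal G_0=-\frac12\sum_{l<l'}r_{ll'}^2+c_3+c_4-\frac1{12}\sum_{l<l'}r_{ll'}^4 .
\]
For Gaussian $\omega$, expand $-\frac12\ln\det(I-\mathsf R+\mathsf D)$. Up to degree four,
\[
\ln\mathcal G_1=-\frac12\tr\mathsf D+\frac14\tr(\mathsf R^2+\mathsf D^2)+\frac16\tr\mathsf R^3-\frac12\tr\mathsf R^2\mathsf D+\frac18\tr\mathsf R^4+\frac16\sum_{l<l'}r_{ll'}^4 .
\]
We have $\tr\mathsf D=\tr\mathsf R^2=2\sum_{l<l'}r_{ll'}^2$ and $\tr\mathsf R^3=6c_3$, together with
\[
\tr\mathsf R^2\mathsf D=\tr\mathsf D^2,\qquad\tr\mathsf R^4=8c_4+2\tr\mathsf D^2-2\sum_{l<l'}r_{ll'}^4 .
\]
The terms $\tr\mathsf D^2$ cancel, and the coefficient of $\sum r_{ll'}^4$ is $-\frac14+\frac16=-\frac1{12}$. So $\mathcal G_0$ and $\mathcal G_1$ agree up to degree four. This proves~\eqref{eq:step}.
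\end{proof}

For part~I of Proposition~\ref{prop:cavity}, take $\varsigma=1$ and $f(u)=(u-a)^2$. Put $\delta_k=\|X_k-S-a\|_2$ and $\delta_*=\max_k\delta_k$. The first assertion of Lemma~\ref{lem:step} gives $B\le2(\delta_k^2+B)^{1/2}+3$, so $B\le K(1+\delta_*)$. Summing~\eqref{eq:step}, we get
\[
\delta_*^2\le\delta_N^2+L(N\rho^5+1)(1+\delta_*)+LN\rho^4 .
\]
By~\eqref{eq:rho}, this implies $\delta_0\le\delta_N+L(1+\sqrt N\rho^2)$.

For part~II, take $\varsigma=0$ and $f(u)=f_{s,M}((u-a_N)/b)$. Then $0<f'\le sf/b$ and $f_*=O_{s,M}(b^{-2})$. The first assertion of Lemma~\ref{lem:step} gives $B\le(2s/b)\min_\iota\varphi_\iota(1)+O_{s,M}(b^{-2})$. Since $N\rho^5+1\le Lb$, the bound~\eqref{eq:step} becomes
\[
|\E f(X_k)-\E f(X_{k-1})|\le\frac{Ls}N\min\{\E f(X_k),\E f(X_{k-1})\}+O_{s,M}\Big(\frac1{Nb}\Big).
\]
Iterating in either direction completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:mixed} part I}
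Fix $W\in\Omega$. In this subsection all expectations are over $H_4$. Let $\cH=\beta H+H_4$ and $p=\lceil\log_2N\rceil$. For $0\le k\le p$, define
\[
\delta_k=\frac{(1-\theta)\theta^k}{1-\theta^{p+1}}\,q,\qquad q_k=\delta_0+\dots+\delta_k,\qquad s_k=\xi'(q_k)-\xi'(q_{k-1}),
\]
with $q_{-1}=0$. Then $q_p=q$, $q-\delta_0\le\theta q$ and $s_k\le2q^2\delta_k$. Put $\xi_k(r)=\xi(q_k+r)-\xi(q_k)-\xi'(q_k)r$.

\emph{Step 1: construction.} We choose orthogonal vectors $u_0,\dots,u_p$ with $|u_k|^2=N\delta_k$. Write $m_k=u_0+\dots+u_k$ and $V_k=\{u_0,\dots,u_k\}^\perp$. We maintain the representation
\begin{equation}\label{eq:induct}
\cH(m_k+x)=\cH(m_k)+h_k\cdot x+\beta H(x)+\Gamma_k(x),\qquad x\in V_k,
\end{equation}
with the following properties. The vectors $u_0,\dots,u_k$ are measurable with respect to $\cF_k=\sigma(h_0,\dots,h_{k-1})$. Given $\cF_k$, the vector $h_k\in V_k$ and the process $\Gamma_k$ are independent, centered and Gaussian, with covariances $s_kI$ and $N\xi_k(R)$.

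We use one standard fact. If the covariance of a centered Gaussian polynomial is a polynomial in $x\cdot x'$, then its homogeneous components are independent, and their covariances are the corresponding monomials.

Take $u_0=\sqrt{N\delta_0}\,e_1$. On $V_0$ we have $H(u_0+x)=H(u_0)+H(x)$, and $H_4(u_0+x)$ has covariance $N\xi(q_0+R)$. Separating its constant and linear components gives~\eqref{eq:induct} for $k=0$.

Suppose that~\eqref{eq:induct} holds for some $k<p$, and write $W_k=W_{V_k}$. Almost surely $h_k$ is not orthogonal to the top eigenspace of $W_k$. So there is a unique $z>\lambda_{\max}(W_k)$ for which
\[
u_{k+1}=\beta^{-1}(z-W_k)^{-1}h_k
\]
has squared norm $N\delta_{k+1}$. The vector $h_k+\beta W_ku_{k+1}=\beta zu_{k+1}$ is orthogonal to $V_{k+1}$. Hence, for $x\in V_{k+1}$,
\[
\cH(m_{k+1}+x)=\cH(m_k)+M_k+\beta H(x)+\Gamma_k(u_{k+1}+x),
\]
where
\[
M_k=h_k\cdot u_{k+1}+\beta H(u_{k+1})=\frac\beta2N\delta_{k+1}z+\frac1{2\beta}\,h_k\cdot(z-W_k)^{-1}h_k .
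\]
Given $\cF_{k+1}$, the process $\Gamma_k(u_{k+1}+x)$ on $V_{k+1}$ has covariance
\[
N\xi_k(\delta_{k+1}+R)=N\xi_k(\delta_{k+1})+Ns_{k+1}R+N\xi_{k+1}(R).
\]
This proves~\eqref{eq:induct} for $k+1$. It also shows that $\E\cH(m_{k+1})=\E\cH(m_k)+\E M_k$.

\emph{Step 2: the energy gained.} Condition on $\cF_k$. Let $\sqrt{s_k}\,g_j$ be the coordinates of $h_k$ in an eigenbasis of $W_k$, ordered by decreasing eigenvalue. Put $\Upsilon=\max_JJ^{-1}\sum_{j\le J}g_j^2$. Doob's inequality for reverse martingales gives $\E\Upsilon^2\le K$.

Let $z_k=z_{V_k}$ be as in the proof of Lemma~\ref{lem:integral}. For $z'\ge z_k$, summation by parts and~\eqref{eq:theta} give
\[
|(z'-W_k)^{-1}h_k|^2\le s_k\Upsilon\tr(z'-W_k)^{-2}\le KNs_k\Upsilon\,(z'-2)^{-1/2}.
\]
If $z\ge z_k$ we integrate this bound, and if $z<z_k$ we use monotonicity. In both cases,
\[
h_k\cdot(z-W_k)^{-1}h_k\ge h_k\cdot(z_k-W_k)^{-1}h_k-KNs_k\Upsilon\sqrt{(z-2)_+}.
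\]
By~\eqref{eq:zetaV}, the first term on the right has conditional mean at least $s_k(N-K\Xi_{V_k}N^{2/3})$. We also have $z\ge2+(z-2)_+-K\Xi_{V_k}N^{-2/3}$, and $\Xi_{V_k}\le K(k+1)\Xi_0$ by~\eqref{eq:interlace}. Insert these bounds in $M_k$, minimize over $(z-2)_+$, and then take expectations. We obtain
\[
\E M_k\ge\beta N\delta_{k+1}+\frac{Ns_k}{2\beta}-K(k+1)\Xi_0\big(N^{2/3}s_k+N^{1/3}\delta_{k+1}\big)-\frac{KNs_k^2}{\delta_{k+1}} .
\]
We sum over $k<p$, using $s_k^2/\delta_{k+1}\le4q^4\delta_k/\theta$ and $Ns_p\le1$. Since $\beta q=\tau$, the initial term is
\[
\E\cH(u_0)=\tfrac12\beta N\delta_0\lambda_1\ge\beta N\delta_0+\tfrac b2(\chi_1-\theta|\chi_1|).
\]
As $N^{2/3}q^3\le\eta^2b$ and $Nq^5\le\eta^4b$, we arrive at
\begin{equation}\label{eq:energy}
\E\cH(m_p)\ge N\tau+\frac N{2\beta}\xi'(q)+\frac b2(\chi_1-\theta|\chi_1|)-Kb\big((\eta^2+\theta)\Xi_0+\eta^4/\theta\big)-1 .
\end{equation}

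\emph{Step 3: restriction to a band.} The projection of $\mu$ onto $V_p^\perp$ has density
\[
e^{O(\ln^2N)}(1-|m|^2/N)^{(N-p-3)/2}
\]
at the point $m$. So the ball of radius $N^{-3}$ around $m_p$ has mass at least $(1-q)^{N/2}e^{-K\ln^2N}$. Given a projection in this ball, the point lies within $KN^{-3}$ of $m_p+\sqrt{1-q}\,w$, where $w$ has law $\mu_{V_p}$. The Lipschitz constant of $\cH$ on $\{|x|^2\le N\}$ has mean at most $KN^2$.

Now use~\eqref{eq:induct} and the identity $\beta(1-q)=1$. The centered field $h_p$ can be dropped by Jensen's inequality. With $\Gamma(w)=\Gamma_p(\sqrt{1-q}\,w)$, this gives
\begin{equation}\label{eq:band}
\E Y\ge\E\cH(m_p)-\frac N2\xi(1)+\frac N2\ln(1-q)+\E\ln\int e^{H+\Gamma}d\mu_{V_p}-K\ln^2N .
\end{equation}

\emph{Step 4: the free energy of the band.} We use the replica coupling argument of Guerra and Toninelli~\cite{GT02}. Condition on $\cF_p$. The covariance of $\Gamma$ is $N\tilde\xi(R)$, where
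\[
0\le\tilde\xi(r)=\xi_p((1-q)r)\le q^2r^2+q|r|^3+r^4/6 .
\]
Let $\nu$ be the probability measure proportional to $e^H\mu_{V_p}$. For $0\le\alpha\le1$, put
\[
D(\alpha)=-\E\ln\int e^{\sqrt\alpha\,\Gamma-\alpha N\tilde\xi(1)/2}d\nu,
\]
and let $\la\cdot\ra_\alpha$ be the corresponding Gibbs average. Gaussian integration by parts and two applications of Jensen's inequality give
\[
D'(\alpha)=\frac N2\E\la\tilde\xi(R)\ra_\alpha\le\E\ln\big\la e^{N\tilde\xi(R)/2}\big\ra_\alpha\le2D(\alpha)+\ln\iint e^{3N\tilde\xi(R)/2}d\nu\,d\nu .
\]
By Lemma~\ref{lem:integral}, $S_{V_p}(1)\ge N/4-N^{o(1)}$. Under $\mu_{V_p}^{\otimes2}$, the probability of $|R|\ge r$ is at most $\exp(-N(r^2/2+r^4/4)+N^{o(1)})$. Corollary~\ref{cor:pair} at inverse temperature one therefore bounds the last logarithm by
\[
\max_{0\le r\le1}\Big\{N\Big(-\frac{r^3}{12}+\frac32q^2r^2+\frac32qr^3\Big)+N^{o(1)}(1+N^{1/3}r)\Big\}\le KNq^6+N^{o(1)}.
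\]
Since $Nq^6\le L$ and $D(0)=0$, Gronwall's inequality gives $D(1)\le N^{o(1)}$. Thus
\[
\E\ln\int e^{H+\Gamma}d\mu_{V_p}\ge\frac N4+\frac N2\big(\xi(1)-\xi(q)-(1-q)\xi'(q)\big)-N^{o(1)}.
\]

Insert this and~\eqref{eq:energy} in~\eqref{eq:band}. The terms containing $\xi(1)$ and $\xi'(q)$ cancel. The remaining deterministic terms add up to
\[
N\big(\tau+\tfrac14-\tfrac12\ln\beta\big)-\tfrac N2\xi(q)=N\phi(\beta)-\tfrac1{12}Nq^4\ge a_N .
\]
This proves part~I.\qed

\subsection{Proof of Proposition~\ref{prop:mixed} part II}
Let $\bar Y=\E[Y\,|\,W]$. We now write $\la\cdot\ra_\alpha$ for the Gibbs average on $\dS$ with exponent $\beta H+\sqrt\alpha H_4$. The Gaussian Poincar\'e inequality and Gaussian integration by parts give
\begin{equation}\label{eq:poincare}
\|Y-\bar Y\|_2^2\le N\E\la\xi(R)\ra_1,
\qquad
S-\bar Y=\frac N2\int_0^1\E\big[\la\xi(R)\ra_\alpha\,\big|\,W\big]\,d\alpha .
\end{equation}
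By Lemma~\ref{lem:overlap}, $\|Y-\bar Y\|_2\le L\sqrt N\rho^2$ and $\|S-\bar Y\|_2\le LN\rho^4$. If $\tau\le N^{-3/10}$, then $N\tau^4\le N\rho^4=o(1)$, and we are done.

Suppose that $\tau\ge N^{-3/10}$, so that $b\ge N^{1/30}$. By~\eqref{eq:rho}, it remains to bound
\[
\Delta=\bar Y-S+\tfrac1{12}N\tau^4 .
\]
Apply part~I with $\theta=\min(\eta^2,1/2)$, together with Lemma~\ref{lem:sphere}. Off $\Omega$ we use $|\Delta|\le N$, which follows from~\eqref{eq:poincare}. We find that the negative part of $\Delta$ satisfies
\[
\|\Delta_-\|_4\le L\eta^2b+N^{o(1)}.
\]
In the other direction, \eqref{eq:kahane} with $f(u)=u$ and~\eqref{eq:center} give
\[
\Delta\le\Delta':=\E\big[S'-N\phi(\beta')\,\big|\,W\big]-\big(S-N\phi(\beta)\big)+K\eta^4b .
\]
Note that $0\le N^{1/3}(\beta'-\beta)\le L$. Lemma~\ref{lem:sphere}, applied at $\beta$ and at $\beta'$, therefore gives
\[
\|\Delta'\|_4\le Lb,\qquad\E\Delta'\le K\eta^4b+N^{o(1)}.
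\]
It follows that $\|\Delta\|_4\le Lb$ and $\|\Delta\|_1=\E\Delta+2\E\Delta_-\le L\eta^2b+N^{o(1)}$. By H\"older's inequality,
\[
\|\Delta\|_2\le\|\Delta\|_1^{1/3}\|\Delta\|_4^{2/3}\le Lb\big(\eta^2+N^{-1/30+o(1)}\big)^{1/3}\le Lb\big(\eta^{2/3}+N^{-1/100}\big).
\]
This proves part~II.\qed

\end{document}
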